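\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=26mm]{geometry}
\numberwithin{equation}{section}
\renewcommand{\paragraph}[1]{\par\medskip\noindent{\itshape #1}\enspace\ignorespaces}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\bP}{\mathbf P}
\title[Zakharov blow-up at large mass]{Stability of the self-similar blow-up rate at large mass for the two-dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
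\begin{abstract}
We prove that blow-up at the self-similar rate $(T-t)^{-1}$ for the two-dimensional Zakharov system is stable far from the critical mass. Stability holds in the full energy space at every mass strictly between the critical mass and twice that mass, and at every larger mass under a finite rotation symmetry. It applies to all self-similar solutions with positive profile in these ranges, and uses no spectral assumption. For radial solutions of any mass, and for even solutions below twice the critical mass, we prove more: negative energy forces finite-time blow-up, every finite-time blow-up is stable, and the rate is at most a power of $(T-t)^{-1}$. The rate is self-similar unless a static bubble forms. The proofs combine an adiabatic invariant, a localized virial identity and a lower bound on Cherenkov radiation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

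The Zakharov system \cite{Z} in the plane, with the sound speed scaled to one, is
\begin{equation}\label{eq:Z}
 i\psi_t+\Delta\psi=n\psi,\qquad n_t=-\diver v,\qquad v_t=-\nabla(n+|\psi|^2).
\end{equation}
It couples a complex Langmuir envelope $\psi$ to a real density $n$ and an ion velocity $v$. We work in the energy space $H^1\times L^2\times L^2$. The divergence-free part of $v$ is constant in time and does not act on the other unknowns, so we take $v$ to be a gradient. The mass, energy and momentum
\[
 M=\int|\psi|^2,\qquad
 H=\int|\nabla\psi|^2+n|\psi|^2+\tfrac12n^2+\tfrac12|v|^2,\qquad
 \bP=\int\Ima(\bar\psi\nabla\psi)+nv
\]
are conserved. Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$. Its mass $M_Q$ is the threshold for finite-time blow-up \cite{GM2}.

\paragraph{Self-similar solutions.}
Following Zakharov and Shur \cite{ZS}, Glangetas and Merle \cite{GM1} constructed exact radial solutions
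\begin{equation}\label{eq:GM}
 (\psi,n,v)=\bigl(\ell^{-1}e^{i\gamma(t)-ia\ell|y|^2/4}P_a(y),\ \ell^{-2}N_a(y),\ \ell^{-2}V_a(y)\bigr),
 \quad y=\frac x\ell,\quad \ell=a(T-t),
\end{equation}
where $P_a>0$ and $\Delta P_a=(1+N_a)P_a$. Simulations show collapse of this form for radial and anisotropic data, with a value of $a$ that depends on the data \cite{LPSSW}. Its stability is listed as an open problem in \cite{CCS}. Ghoul, Liu and Masmoudi \cite{GLM} proved asymptotic stability for small $a$, that is, for mass close to $M_Q$. Their argument rests on computer-assisted spectral inequalities at $Q$, which give no information at larger mass.

\paragraph{Blow-up criteria and rates.}
Merle \cite{M2} proved $\|\nabla\psi(t)\|_2\gtrsim(T-t)^{-1}$ for every finite-time blow-up solution. He also showed that radial solutions of negative energy blow up in finite or infinite time \cite{M1}. Liu \cite{Liu} has recently excluded the second possibility. To our knowledge, the literature contains no upper bound on the rate at large mass, apart from explicit solutions and solutions built from them. For the mass-critical Schr\"odinger equation, the upper bounds of Merle and Rapha\"el \cite{MR} likewise need a mass close to $M_Q$.

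\paragraph{Earlier ideas used here.}
The localized virial identity is Merle's \cite{M1} and builds on \cite{OT}. The use of a weight that is quadratic at the origin together with a shrinking radius is due to Liu \cite{Liu}; Lemma~\ref{lem:riccati} is his argument. The ground state of $-\Delta+n$ serves for modulation in \cite{GLM}. Our adiabatic estimate uses the classical integration by parts of adiabatic theory \cite{Kato}. Nonlinear adiabatic theorems, and the persistence of a spectral gap by energy conservation, are known for the Landau--Pekar equations \cite{FG,LRSS,FRS}. Candy and Nakanishi \cite{CN} use a moving virial to exclude time-like trajectories for the four-dimensional Zakharov system.

\subsection{The trapped mass and main theorems}

For real $n\in L^2$ let $\mu(n)=\inf\operatorname{spec}(-\Delta+n)\le0$. If $\mu(n)<0$, let $\phi(n)>0$ be the normalized ground state. Along a solution we define the scale and the \emph{trapped mass} by
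\[
 \lambda(t)=|\mu(n(t))|^{-1/2},\qquad m(t)=|\pair{\psi(t)}{\phi(n(t))}|^2 .
\]
A solution is \emph{$k$-symmetric} if it is invariant under the rotation by $2\pi/k$. The case $k=1$ imposes nothing, and $k=2$ means that $\psi$ and $n$ are even. Put $k_*=\max\{2,k\}$, and let $T$ be the maximal forward time of existence. We say that a solution blows up \emph{at the self-similar rate} if $T<\infty$ and, for $t$ near $T$,
\begin{equation}\label{eq:rate}
 \|\nabla\psi(t)\|_2\asymp\|n(t)\|_2\asymp\frac1{T-t},\qquad \|v(t)\|_2\lesssim\frac1{T-t}.
\end{equation}

\begin{theorem}[Stable blow-up at the self-similar rate]\label{thm:A}
Let $k\ge1$, $M_Q<M_0<k_*M_Q$ and $0<\nu\le\frac12$. There are $\eps,C>0$ with the following property. Consider a $k$-symmetric solution such that, with $\lambda_0=\lambda(0)$,
\begin{equation}\label{eq:hyp}
 |M-M_0|<\eps,\quad M-m(0)<\eps,\quad \lambda_0<\eps,\quad H<\eps\lambda_0^{-2},\quad|\bP|<\eps\lambda_0^{-2}.
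\end{equation}
Assume either that
\begin{enumerate}
\item[(a)] $H<-\nu^2M\lambda_0^{-2}$, or that
\item[(b)] $\lambda$ drops below $\lambda_0/C$ before it first reaches $\lambda_0/\nu$.
\end{enumerate}
Then $T\le C\lambda_0$, and \eqref{eq:rate} holds on $[0,T)$ with constants depending only on $k,M_0,\nu$. Moreover $m_\infty=\lim_{t\uparrow T}m(t)$ exists and $|m_\infty-m(0)|\le C\lambda_0$.
\end{theorem}

These hypotheses are open among $k$-symmetric data, and they do not ask the data to be near a given profile. For example, take any $k$-symmetric $n_0\in L^2$ with $\frac12\|n_0\|_2^2<M_0|\mu(n_0)|$, such as $-Q^2$. Then
\[
 \bigl(\sqrt{M_0}\,\ell^{-1}\phi(n_0)(x/\ell),\ \ell^{-2}n_0(x/\ell),\ 0\bigr)
\]
satisfies \eqref{eq:hyp} and (a) for a suitable $\nu$ and all small $\ell$.

\begin{corollary}[Self-similar solutions]\label{cor:GM}
Consider any solution \eqref{eq:GM} in the energy space with $P_a>0$, and let $k\ge1$ satisfy $\|P_a\|_2^2<k_*M_Q$. All $k$-symmetric data close enough to its initial datum blow up at the self-similar rate. Their blow-up time and trapped mass $m_\infty$ tend to $T$ and $\|P_a\|_2^2$ as the distance tends to zero. If $\|P_a\|_2^2<2M_Q$, no symmetry is required.
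\end{corollary}

The second theorem makes no assumption on how the mass is distributed. A \emph{static state} is a finite or infinite orthogonal family $(\phi_i)$ in $H^2$ such that
\begin{equation}\label{eq:static}
 \sum_i\|\phi_i\|_{H^1}^2<\infty,\qquad \rho=\sum_i|\phi_i|^2,\qquad
 (-\Delta-\rho)\phi_i=\mu_i\phi_i,\qquad \mu(-\rho)=-1 .
\end{equation}
Its mass is $\int\rho$. Its \emph{ground mass} is $\|\phi_i\|_2^2$ for the index with $\mu_i=-1$, and is zero if there is no such index.

\begin{theorem}[All symmetric solutions]\label{thm:B}
Let $k\ge2$, and consider a $k$-symmetric solution with $M<(1+\frac k2)M_Q$.

\textup{(i) Blow-up criterion.} If $H<0$, then $T<\infty$.

\textup{(ii) Upper bounds and stability.} If $T<\infty$, there are $C,p>0$ such that, for $t$ near $T$,
\begin{equation}\label{eq:upper}
 \int_0^t\|v(s)\|_2^2\,ds\le\frac C{T-t},\qquad
 \|\nabla\psi(t)\|_2+\|n(t)\|_2+\|v(t)\|_2\le\frac C{(T-t)^p},
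\end{equation}
and $m_\infty=\lim_{t\uparrow T}m(t)$ exists. All nearby $k$-symmetric data also blow up in finite time, and $T$ and $m_\infty$ depend continuously on the data.

\textup{(iii) The exact rate.} If $T<\infty$, then either the rate is self-similar, or there is a static state with ground mass $m_\infty$ and mass at most $M$. There is an absolute constant $m_*$ such that the first alternative holds for every radial solution with $m_\infty>m_*$.
\end{theorem}

Theorem~\ref{thm:B} covers radial solutions of every mass, by taking $k$ large, and all even solutions with $M<2M_Q$. Part (ii) has no analogue for the mass-critical Schr\"odinger equation, whose minimal-mass blow-up solution is a limit of global solutions.

\begin{remark}[What is not proved]
We prove stability of the blow-up, of its rate and of the trapped mass. Unlike \cite{GLM}, we do not prove convergence to a profile. We do not treat data without symmetry when $M\ge2M_Q$, where our spectral gap estimate fails. We also do not know whether the static alternative in Theorem~\ref{thm:B}(iii) ever occurs.
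\end{remark}

\subsection{Outline of the proof}

\paragraph{The adiabatic invariant.}
At scale $\lambda$ the well $n$ changes in time $\lambda$, while $\psi$ oscillates in time $\lambda^2$. Below the mass $k_*M_Q$, energy conservation keeps a uniform gap above the ground state. Therefore $m(t)$ is almost constant (Section~\ref{sec:well}).

\paragraph{Static limits.}
If $\|v\|_2\ll\lambda^{-1}$ for a time of order $\lambda$, a rescaled solution converges to a static state. If nearly all the mass is trapped, that state must be $Q$, which has the wrong mass. So $\|v\|_2^2\gtrsim\lambda^{-2}$ on average (Section~\ref{sec:static}). This bound replaces a spectral analysis.

\paragraph{The virial estimate.}
The localized virial identity bounds $\int\|v\|_2^2\,dt$ from above. Comparing the two bounds gives the rate. For symmetric solutions the virial is centered at the origin (Sections~\ref{sec:virial} and~\ref{sec:sym}).

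\paragraph{Motion of the center.}
Without symmetry the virial must follow the well, and it keeps its sign when the speed is at most $5/4$. A faster well would be a supersonic positive source for the wave equation. We show that it would radiate more energy than is available (Section~\ref{sec:nonsym}).

\section{Notation}\label{sec:notation}

We write $\|\cdot\|$ for the $L^2(\R^2)$ norm, $\pair fg=\int f\bar g$, $H_+=\max\{H,0\}$, and
\[
 q_n(f)=\int|\nabla f|^2+n|f|^2 .
\]

\subsection{Energy solutions}
We use the local theory of \cite{BC,San}. Each datum in the energy space generates a maximal solution that is continuous in that space. The local existence time is bounded below on bounded sets of data. The solution depends continuously on the datum on compact subintervals of $[0,T)$, and higher Sobolev regularity persists. We differentiate in time only for smooth solutions. The resulting integrated estimates are continuous in the energy space, so they hold for all solutions by approximation on compact intervals.

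\subsection{Deep wells}
The sharp inequality \cite{W}
\begin{equation}\label{eq:GN}
 \int|f|^4\le\frac2{M_Q}\|f\|^2\|\nabla f\|^2
\end{equation}
implies
\begin{equation}\label{eq:LT}
 q_n(f)\ge-\frac{\|n\|^2}{2M_Q}\|f\|^2 .
\end{equation}
Since $H=q_n(\psi)+\frac12\|n\|^2+\frac12\|v\|^2$, we obtain
\begin{equation}\label{eq:energy}
 M_Q|\mu|\le\tfrac12\|n\|^2,\qquad \tfrac12\|n\|^2+\tfrac12\|v\|^2\le H+M|\mu|.
\end{equation}
By \eqref{eq:GN}, both $\|\nabla\psi\|^2$ and $\frac12\|n\|^2$ are at most $H+C\|n\|\|\nabla\psi\|$. Hence
\begin{equation}\label{eq:norm}
 \|\nabla\psi\|^2+\|n\|^2+\|v\|^2\le C(H_++|\mu|).
\end{equation}
In particular, $T<\infty$ implies $\lambda(t)\to0$.

Fix $k\ge1$, $\bar M$ and $0<\delta<M_Q/2$ with $\bar M+\delta<k_*M_Q$. From now on all solutions are $k$-symmetric with $M\le\bar M$, and constants may depend on $k,\bar M,\delta$. A solution is \emph{deep} at time $t$ if $\mu<0$ and $H\lambda^2\le\delta$. The inequalities above then give
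\begin{equation}\label{eq:deep}
 \|\nabla\psi\|\asymp\|n\|\asymp\lambda^{-1},\qquad\|v\|\le C\lambda^{-1},
\end{equation}
and $\lambda^2n(\lambda\,\cdot)$ belongs to
\[
 \mathcal W=\bigl\{N\in L^2\ \text{real and $k$-symmetric}:\ \mu(N)=-1,\ \tfrac12\|N\|^2\le\bar M+\delta\bigr\}.
\]
Smooth approximations of a deep solution are deep after a slight increase of $\bar M$ and $\delta$.

The rescaled fields $(\Psi,N,V)(s,y)=(\ell\psi,\ell^2n,\ell^2v)(t_0+\ell s,x_0+\ell y)$ satisfy
\begin{equation}\label{eq:rescaled}
 i\ell\Psi_s=(-\Delta+N)\Psi,\qquad N_s=-\diver V,\qquad V_s=-\nabla(N+|\Psi|^2).
\end{equation}

\section{Spectral gap and adiabatic invariance}\label{sec:well}

\subsection{Uniform estimates for the ground state}

\begin{lemma}[A single well]\label{lem:single}
For each $\eta>0$ there is $K$ with the following property. Every $N\in\mathcal W$ has a center $y_0$, equal to $0$ if $k\ge2$, such that
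\begin{equation}\label{eq:ext}
 q_N(f)\ge-\Bigl(\frac{\frac12\|N\|^2-M_Q}{kM_Q}+\eta\Bigr)\|f\|^2
\end{equation}
for all $f\in H^1$ that vanish on $B(y_0,K)$.
\end{lemma}

\begin{proof}
Take a partition $\sum\chi_i^2=1$ with $\sum|\nabla\chi_i|^2\le CL^{-2}$, where the support $U_i$ of $\chi_i$ has diameter at most $L$. The localization formula
\begin{equation}\label{eq:IMS}
 q_N(f)=\sum_iq_N(\chi_if)-\int\sum_i|\nabla\chi_i|^2|f|^2
\end{equation}
and \eqref{eq:LT} give
\begin{equation}\label{eq:cells}
 q_N(f)\ge-\Bigl(\max_{\chi_if\ne0}\frac{\|N\|^2_{L^2(U_i)}}{2M_Q}+\frac C{L^2}\Bigr)\|f\|^2 .
\end{equation}
With $f=\phi(N)$ we find a cell $U_0$ such that $\frac12\|N\|_{L^2(U_0)}^2\ge M_Q-CL^{-2}$.

If $k\ge2$, a cell at distance at least $kL$ from the origin has $k$ disjoint rotated copies. Since $\frac12\|N\|^2\le\bar M+\delta<kM_Q$, the cell $U_0$ is not of this kind when $L$ is large. Thus $U_0\subset B:=B(y_0,(k+1)L)$, where $y_0=0$ if $k\ge2$ and $y_0\in U_0$ if $k=1$.

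Let $f$ vanish on $B(y_0,(k+3)L)$. If $\chi_if\ne0$, the $k$ rotated copies of $U_i$ are disjoint and lie outside $B$. Hence
\[
 \tfrac k2\|N\|^2_{L^2(U_i)}\le\tfrac12\|N\|^2-M_Q+CL^{-2}.
\]
Insert this in \eqref{eq:cells} and take $L$ large.
\end{proof}

For $N\in\mathcal W$, let $G_N$ be the inverse of $-\Delta+N+1$ on $\phi(N)^\perp$, extended by zero on $\phi(N)$.

\begin{lemma}[Gap and compactness]\label{lem:gap}
Uniformly for $N\in\mathcal W$ and $s\in\{0,1,2\}$,
\begin{equation}\label{eq:gap}
 \|\phi(N)\|_{H^2}+\int|y-y_0|^2\phi(N)^2+\|G_N\|_{H^{s-2}\to H^s}\le C .
\end{equation}
If $N_j\in\mathcal W$ have center $0$ and $N_j\rightharpoonup N$ in $L^2$, then $\mu(N)=-1$ and $\phi(N_j)\to\phi(N)$ in $L^2$.
\end{lemma}

\begin{proof}
Fix $\eta$ so that the bracket in \eqref{eq:ext} is at most some $\theta<1$ on $\mathcal W$. This is possible because $\bar M+\delta<(k+1)M_Q$. Translate $y_0$ to $0$ and put $\Phi=\phi(N)$. For a bounded Lipschitz function $\zeta$, the eigenvalue equation gives
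\[
 q_N(\zeta\Phi)=-\|\zeta\Phi\|^2+\|\Phi\nabla\zeta\|^2 .
\]
With $\zeta=\min\{(|y|-K)_+,L\}$ we get $(1-\theta)\|\zeta\Phi\|^2\le1$. Letting $L\to\infty$ proves the moment bound.

Now let $N_j\rightharpoonup N$, $\|f_j\|=1$ and $q_{N_j}(f_j)\to-1$. Then $(f_j)$ is bounded in $H^1$. Apply \eqref{eq:IMS} with two cutoffs that change on $L\le|y|\le2L$, where $L\ge K$. By \eqref{eq:ext},
\[
 (1-\theta)\|f_j\|^2_{L^2(|y|>2L)}\le CL^{-2}+o(1).
\]
So a subsequence converges in $L^2\cap L^4$ to some $f$ with $\|f\|=1$ and $q_N(f)\le-1$. Also $q_N(g)=\lim q_{N_j}(g)\ge-\|g\|^2$ for every $g\in H^1$. Hence $\mu(N)=-1$ and $f$ is a multiple of $\phi(N)$.

Taking $f_j=\phi(N_j)$ proves the last assertion. If the gap above $-1$ were not uniform, we could also take $f_j\perp\phi(N_j)$. This would give two orthogonal ground states of $-\Delta+N$, which is impossible. So $G_N$ is uniformly bounded on $L^2$.

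Finally $\|Nf\|\le\|N\|\|f\|_\infty\le\frac12\|\Delta f\|+C\|f\|$. This gives the bound on $\Phi$ and the case $s=2$. Duality and interpolation give the other cases.
\end{proof}

\subsection{Evolution of the scale, center and trapped mass}

For a deep solution write $\phi=\phi(n(t))$ and $X(t)=\int x\phi^2$. By \eqref{eq:gap},
\begin{equation}\label{eq:moment}
 \int|x-X|^2\phi^2\le C\lambda^2,\qquad\|\phi\|_\infty+\|\nabla\phi\|\le C\lambda^{-1}.
\end{equation}

\begin{proposition}[Adiabatic invariance]\label{prop:adiabatic}
On an interval where the solution is deep,
\begin{gather}
 |\lambda_t|+|X_t|\le C\lambda\|v\|\le C_0,\label{eq:lip}\\
 |m(t_2)-m(t_1)|\le C\bigl(|t_2-t_1|+\lambda(t_1)+\lambda(t_2)\bigr).\label{eq:adiabatic}
\end{gather}
\end{proposition}

\begin{proof}
\paragraph{Derivatives of the ground state.}
Since $\phi_t\perp\phi$, there is a unique real $\chi\perp\phi$ with $(-\Delta+n-\mu)\chi=\phi_t$. We claim that
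\begin{equation}\label{eq:chi}
 |\mu_t|\le C\lambda^{-2}\|v\|,\qquad\|\phi_t\|\le C\|v\|,\qquad\|\chi\|\le C\lambda,\qquad\|\chi_t\|\le C .
\end{equation}
Rescale at a given time with $\ell=\lambda$. By \eqref{eq:rescaled} and \eqref{eq:deep}, at $s=0$,
\[
 \|N_s\|_{H^{-1}}\le\|V\|=\lambda\|v\|\le C,\qquad
 \|N_{ss}\|_{H^{-2}}\le\|N+|\Psi|^2\|\le C .
\]
Let $\Phi$ and $\tilde\mu$ be the ground state and eigenvalue of $-\Delta+N$. Let $\Xi\perp\Phi$ solve $(-\Delta+N-\tilde\mu)\Xi=\Phi_s$. Differentiating these equations gives, at $s=0$ and with $G=G_N$,
\begin{align*}
 \tilde\mu_s&=\int N_s\Phi^2,\qquad\Phi_s=-G(N_s\Phi),\qquad\Xi=G\Phi_s,\\
 \Xi_s&=-G^2\bigl(N_{ss}\Phi+2(N_s-\tilde\mu_s)\Phi_s\bigr)-G\bigl((N_s-\tilde\mu_s)\Xi\bigr)-\pair\Xi{\Phi_s}\Phi .
\end{align*}
In the plane, multiplication by an $H^2$ function is bounded on $H^r$ for $|r|\le2$. By duality, $H^1\cdot H^{-1}\subset H^{-2}$. So \eqref{eq:gap} gives
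\[
 |\tilde\mu_s|+\|\Phi_s\|_{H^1}+\|\Xi\|_{H^2}\le C\|V\|,\qquad\|\Xi_s\|\le C .
\]
Scaling back proves \eqref{eq:chi}, and with it the bound on $\lambda_t$.

For a bounded $1$-Lipschitz function $g$ we have $\frac d{dt}\int g\phi^2=2\int(g-g(X))\phi\phi_t$. By \eqref{eq:moment} this is at most $C\lambda\|v\|$ in modulus. Approximating the coordinate functions proves \eqref{eq:lip}.

\paragraph{The corrected mass.}
Put $c=\pair\psi\phi$, $b=\pair\psi{\phi_t}$ and $d=\pair\psi\chi$. The Schr\"odinger equation gives
\[
 c_t=-i\mu c+b,\qquad d_t=-i\mu d-ib+\pair\psi{\chi_t}.
\]
Therefore
\[
 \frac d{dt}\bigl(|c|^2+2\Ima(\bar cd)\bigr)=2\Ima\bigl(\bar bd+\bar c\pair\psi{\chi_t}\bigr).
\]
By \eqref{eq:chi}, the right side is bounded and $|\bar cd|\le C\lambda$. Integration proves \eqref{eq:adiabatic}.
\end{proof}

Suppose that $T<\infty$ and $H\le\bar H$. Integrate \eqref{eq:lip} backward from $T$. A continuity argument gives $\tau_0=\tau_0(\bar H)>0$ such that the solution is deep when $T-t\le\tau_0$. For these times $m_\infty$ exists by \eqref{eq:adiabatic}, and
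\begin{equation}\label{eq:final}
 \lambda(t)\le C_0(T-t),\qquad|m(t)-m_\infty|\le C(T-t).
\end{equation}
The first inequality is Merle's lower bound \cite{M2} in this class.

\section{Static limits and a lower bound on the velocity}\label{sec:static}

Put $\omega=1/(2C_0)$. If a solution is deep on $[t,t+\omega\lambda(t)]$, then $\lambda$ stays within a factor two of $\lambda(t)$ there.

\begin{proposition}[Static limits]\label{prop:static}
Consider a sequence of solutions, the $j$th being deep on $I_j=[t_j,t_j+\omega\lambda_j]$, where $\lambda_j$ is its scale at $t_j$. Assume that
\[
 \lambda_j\to0,\qquad\lambda_j\int_{I_j}\|v_j\|^2\,dt\to0,\qquad m_j(t_j)\to m,\qquad M_j\to M .
\]
Then there is a static state with ground mass $m$ and mass at most $M$. Its components are radial if the solutions are radial.
\end{proposition}

\begin{proof}
\paragraph{Limit of the well.}
Rescale at time $t_j$ with $\ell=\lambda_j$, placing the center of the well at the origin. The fields $(\Psi_j,N_j,V_j)$ are bounded in the energy space for $s\in[0,\omega]$, and $\int_0^\omega\|V_j\|^2\,ds\to0$. Pass to a subsequence with $N_j(0)\rightharpoonup N$. By Lemma~\ref{lem:gap}, $\mu(N)=-1$ and $\phi(N_j(0))\to\Phi:=\phi(N)$. By \eqref{eq:rescaled}, \eqref{eq:chi} and \eqref{eq:adiabatic}, uniformly in $s$,
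\begin{equation}\label{eq:uniform}
 N_j(s)\rightharpoonup N,\qquad\phi(N_j(s))\to\Phi,\qquad|\pair{\Psi_j(s)}\Phi|^2\to m .
\end{equation}

\paragraph{Limit of the field.}
Fix $0\le\zeta\in C_c^\infty(0,\omega)$ with $\int\zeta=1$. Define nonnegative operators by
\[
 \gamma_jf=\int\zeta(s)\pair f{\Psi_j(s)}\Psi_j(s)\,ds .
\]
With $J=(1-\Delta)^{1/2}$, the operators $J\gamma_jJ$ are bounded in trace class. Along a subsequence they converge weak-$*$ to $J\gamma J$, where $\gamma\ge0$ and $\operatorname{tr}\gamma\le M$. For $g\in C_c(\R^2)$ the operator $J^{-1}gJ^{-1}$ is compact. So the densities $\int\zeta|\Psi_j|^2\,ds$, which are bounded in $L^2$, converge weakly to the density $\rho$ of $\gamma$. The last equation in \eqref{eq:rescaled} gives
\[
 \nabla\int\zeta\,(N_j+|\Psi_j|^2)\,ds=\int\zeta'V_j\,ds\to0 .
\]
Hence $N=-\rho$.

\paragraph{Commutation.}
Let $h_j=-\Delta+N_j(s)$ and $h=-\Delta+N$. For $f,g\in C_c^\infty$,
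\[
 -i\lambda_j\partial_s\bigl(\pair f{\Psi_j}\pair{\Psi_j}g\bigr)
 =\pair{h_jf}{\Psi_j}\pair{\Psi_j}g-\pair f{\Psi_j}\pair{\Psi_j}{h_jg}.
\]
After integration against $\zeta$, the left side tends to zero. On the right we may replace $h_j$ by $h$, because of \eqref{eq:uniform} and the local compactness of $H^1$ in $L^2$. Thus $\pair{\gamma hf}g=\pair{\gamma f}{hg}$. Since $C_c^\infty$ is a core for $h$, the operator $\gamma$ commutes with $h$.

The eigenspaces of $\gamma$ with positive eigenvalue are finite dimensional and invariant under $h$. So $\gamma=\sum_i\pair{\cdot}{\phi_i}\phi_i$ with orthogonal eigenfunctions $\phi_i$ of $h$. They satisfy \eqref{eq:static}. The ground mass is $\pair{\gamma\Phi}\Phi$, which equals $m$ by \eqref{eq:uniform}. For radial solutions the range of $\gamma$ consists of radial functions.
\end{proof}

\begin{corollary}[Lower bound on the velocity]\label{cor:lower}
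Let $\underline M>M_Q$. There are $\eps_1,C>0$ with the following property. Suppose that $M\ge\underline M$, and that on $[t_1,t_2]$ the solution is deep with $\lambda\le\eps_1$ and $M-m\le\eps_1$. Then
\begin{equation}\label{eq:lower}
 \int_{t_1}^{t_2}\lambda^{-2}\,dt\le C\int_{t_1}^{t_2}\|v\|^2\,dt+\frac C{\lambda(t_2)} .
\end{equation}
\end{corollary}

\begin{proof}
We claim that, for $\eps_1$ small, $\int\|v\|^2\,dt\ge c/\lambda(t)$ on each block $[t,t+\omega\lambda(t)]\subset[t_1,t_2]$. Otherwise Proposition~\ref{prop:static} gives a static state with ground mass $m\ge\underline M$ and mass at most $m$. Then $\rho=m\Phi^2$, so $u=\sqrt m\,\Phi$ is a positive $H^2$ solution of $\Delta u-u+u^3=0$. Such a solution is a translate of $Q$ \cite{GNN,Kwong}. This contradicts $m>M_Q$.

Now sum over consecutive blocks. The last, incomplete block contributes at most $C/\lambda(t_2)$ to the left side of \eqref{eq:lower}.
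\end{proof}

\section{The localized virial estimate}\label{sec:virial}

Let $Y(t)\in\R^2$ and $R(t)>0$ be Lipschitz. With $z=x-Y$, define
\[
 h=\frac{|z|^2}{R^2+|z|^2},\qquad F=(1-h)z,\qquad B=I-\nabla F,\qquad w=\operatorname{tr}B .
\]
The symmetric matrix $B$ has eigenvalues $h$ and $h(3-2h)$. Thus $w=4h-2h^2$, and
\begin{equation}\label{eq:weights}
 B\ge h,\qquad h\le\tfrac w2\le2h,\qquad|B|^2\le\tfrac98\cdot\tfrac32\cdot\tfrac w2,\qquad
 R^{-1}|F|\le\sqrt h,\qquad|\partial_RF|\le\sqrt h .
\end{equation}
The third inequality combines $|B|\le\frac98$ with $|B|\le\frac34w$. Let
\[
 \mathbf p=\Ima(\bar\psi\nabla\psi)+nv,\qquad W=-\int F\cdot\mathbf p .
\]

\begin{lemma}\label{lem:virial}
For $0<\eta<1$, in the integrated sense,
\begin{equation}\label{eq:virial}
\begin{aligned}
 W_t\ge{}&\frac34\|v\|^2+2\int h|\nabla\psi|^2+\eta\int\frac w2n^2-\frac2{1-\eta}\int h|\psi|^4-2H-\frac C{R^2}\\
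 &+Y_t\cdot\bP-\int BY_t\cdot\mathbf p-|R_t|\int\sqrt h\,|\mathbf p| .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Since $v$ is a gradient, \eqref{eq:Z} gives the local conservation law
\[
 \partial_t\mathbf p_j+\partial_l\bigl(2\Rea\partial_l\bar\psi\,\partial_j\psi+v_lv_j\bigr)
 +\partial_j\bigl(n|\psi|^2+\tfrac12n^2-\tfrac12|v|^2-\tfrac12\Delta|\psi|^2\bigr)=0 .
\]
Pair it with $F$, write $\nabla F=I-B$, and use the definition of $H$:
\begin{align*}
 W_t={}&-\int F_t\cdot\mathbf p-2H+2\Rea\int B\nabla\psi\cdot\nabla\bar\psi
 +\int\Bigl(\bigl(1-\tfrac w2\bigr)|v|^2+Bv\cdot v\Bigr)\\
 &+\int w\bigl(\tfrac12n^2+n|\psi|^2\bigr)-\frac12\int|\psi|^2\Delta w .
\end{align*}
Here $F_t=-(I-B)Y_t+R_t\partial_RF$ and $|\Delta w|\le CR^{-2}$. The coefficient of $|v|^2$ is at least $1-h+h^2\ge\frac34$. Finally,
\[
 \tfrac12n^2+n|\psi|^2\ge\tfrac\eta2n^2-\tfrac1{2(1-\eta)}|\psi|^4 .
\]
Together with \eqref{eq:weights}, these facts prove \eqref{eq:virial}.
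\end{proof}

\section{Blow-up and upper bounds for symmetric solutions}\label{sec:sym}

In this section $k\ge2$ and $Y=0$. We choose $\bar M>M$ and $\delta$ with $\bar M+\delta<(1+\frac k2)M_Q$. This number is at most $kM_Q$, so the preceding results apply.

\subsection{Absorption of the quartic term}

\begin{lemma}\label{lem:quartic}
There are $\theta<1$ and $C$ such that, at all times and for all $R>0$,
\begin{equation}\label{eq:quartic}
 \int h|\psi|^4\le\theta\int h|\nabla\psi|^2+C(R^{-2}+H_+).
\end{equation}
\end{lemma}

\begin{proof}
If the solution is not deep, then $\delta|\mu|\le H_+$, and \eqref{eq:norm} gives $\int|\psi|^4\le CH_+$. Assume that it is deep, and let $\eta>0$ be small.

\paragraph{The mass of the core.}
Rescale with $\ell=\lambda$. Take $K\ge\eta^{-1}$ as in Lemma~\ref{lem:single}, and let $M_{\rm in}$ be the mass of $\psi$ in $B(0,2K\lambda)$. Use \eqref{eq:IMS} with two cutoffs that change on $K\le|y|\le2K$. Bound the inner piece by $\mu(N)=-1$ and the outer piece by \eqref{eq:ext}. Since $M\le kM_Q$ and $\frac12\|N\|^2\ge M_Q$,
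\[
 \delta\ge\lambda^2H\ge\tfrac12\|N\|^2-M_{\rm in}-\bigl(\tfrac12\|N\|^2-M_Q\bigr)-C\eta .
\]
So the mass outside $B(0,2K\lambda)$ is at most $\bar M+\delta-M_Q+C\eta$. For small $\eta$, this is less than $\frac k2M_Q$ by a fixed margin.

\paragraph{An inequality on sectors.}
For $k$-symmetric $f\in H^1$ we claim that
\begin{equation}\label{eq:sector}
 \int h|f|^4\le(1+C\eta)\frac{2\|f\|^2}{kM_Q}\int h|\nabla f|^2+\frac{C_\eta}{R^2}\|f\|^4 .
\end{equation}
Choose a smooth $\chi$ supported in $(0,\eta)\times(0,2\pi/k)$, with $0\le\chi\le1$ and $0<\int\chi^2\le(1+\eta)\int\chi^4$. In polar coordinates put $\chi_{\sigma,\beta}=\chi(\log r-\sigma,\vartheta-\beta)$. By symmetry, $\|\chi_{\sigma,\beta}f\|^2\le\|f\|^2/k$. So \eqref{eq:GN} gives
\[
 \int\chi_{\sigma,\beta}^4|f|^4\le\frac{2\|f\|^2}{kM_Q}
 \Bigl((1+\eta)\int\chi_{\sigma,\beta}^2|\nabla f|^2+C_\eta\int_{\operatorname{supp}\chi_{\sigma,\beta}}\frac{|f|^2}{r^2}\Bigr).
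\]
On the support, $h(e^\sigma)\le h(r)\le e^{2\eta}h(e^\sigma)$. Multiply by $h(e^\sigma)$ and integrate over $\sigma\in\R$ and $\beta\in[0,2\pi]$. Since $h/r^2\le R^{-2}$, this proves \eqref{eq:sector}.

\paragraph{Conclusion.}
Let $\zeta$ be a radial cutoff that vanishes for $r\le2K\lambda$, equals one for $r\ge4K\lambda$, and satisfies $|\nabla\zeta|\le C/r$. Apply \eqref{eq:sector} to $f=\zeta\psi$, and note that
\[
 \int h|\nabla f|^2\le(1+\eta)\int h|\nabla\psi|^2+C_\eta R^{-2}.
\]
For small $\eta$, the total coefficient of $\int h|\nabla\psi|^2$ is less than one. In the remaining ball, \eqref{eq:deep} gives
\[
 \int_{r\le4K\lambda}h|\psi|^4\le16K^2\lambda^2R^{-2}\int|\psi|^4\le CR^{-2}.\qedhere
\]
\end{proof}

Put $D=\|v\|^2+\int h(n^2+|\nabla\psi|^2)$. Then $\int\sqrt h\,|\mathbf p|\le D+M$, and hence $|W|\le R(D+M)$. Insert \eqref{eq:quartic} in \eqref{eq:virial} with $\eta$ small. For some $\kappa>0$ we obtain
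\begin{equation}\label{eq:virial2}
 W_t\ge3\kappa D-|R_t|(D+M)-2H-C(R^{-2}+H_+).
\end{equation}
If $H\le\bar H$, $R\le\bar R$ and $|R_t|\le\kappa$, it follows that
\begin{equation}\label{eq:virial3}
 W_t\ge2\kappa D-C_1R^{-2},\qquad W_t\ge2\kappa|W|/R-C_1R^{-2},
\end{equation}
where $C_1$ depends on $\bar H$ and $\bar R$. We write $W_R(t)$ to display the radius.

\begin{lemma}[Shrinking radius]\label{lem:riccati}
Let $H\le\bar H$ and $R_1\le\bar R$. If $R_1W_{R_1}(t_1)>C_1/\kappa$, then $T\le t_1+R_1/\kappa$.
\end{lemma}

\begin{proof}
Let $R(t)=R_1-\kappa(t-t_1)$. By \eqref{eq:virial3}, $(RW)_t\ge R^{-1}(\kappa RW-C_1)$ as long as $W\ge0$. So $RW$ stays above $C_1/\kappa$. If the solution existed at time $t_1+R_1/\kappa$, then $|RW|\le R^2\int|\mathbf p|$ would tend to zero there.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\paragraph{Step 1. Negative energy.}
For a large fixed $R$, \eqref{eq:virial2} gives $W_t\ge|H|$. If $T=\infty$, then $W_R(t)\to\infty$. Lemma~\ref{lem:riccati} then gives $T<\infty$, a contradiction. This proves (i).

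\paragraph{Step 2. Upper bounds.}
Let $T<\infty$ and $R(t)=\frac\kappa2(T-t)$. Since $t+R(t)/\kappa<T$, Lemma~\ref{lem:riccati} forces $W\le C_1/(\kappa R(t))$. Integrating the first inequality in \eqref{eq:virial3} gives
\[
 2\kappa\int_0^tD\,ds\le W(t)-W(0)+C_1\int_0^tR^{-2}\,ds\le\frac C{T-t}.
\]
This is the first bound in \eqref{eq:upper}. By Cauchy--Schwarz, $\int\|v\|\,dt\le C$ on each interval $[T-2\tau,T-\tau]$. By \eqref{eq:lip}, $\log\lambda$ changes by a bounded amount on each such interval near $T$. Hence $\lambda\ge c(T-t)^p$, and \eqref{eq:deep} gives the second bound. The limit $m_\infty$ exists by \eqref{eq:final}.

\paragraph{Step 3. Stability.}
Since $\log\lambda\to-\infty$, \eqref{eq:lip} gives $\int_0^T\|v\|\,dt=\infty$. Hence also $\int_0^T\|v\|^2\,dt=\infty$. Take $\bar H>H$ and $\bar R=1$, and fix any $R\le1$. By \eqref{eq:virial3}, $W_R(t)\to\infty$ as $t\uparrow T$. So $RW_R(t_1)>C_1/\kappa$ for some $t_1<T$.

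This strict inequality persists for nearby data. By Lemma~\ref{lem:riccati}, they blow up before $T+R/\kappa$. Thus blow-up is stable and $T$ is upper semicontinuous. The local theory makes $T$ lower semicontinuous. For fixed $t$ near $T$, $m(t)$ depends continuously on the data. The locally uniform estimate \eqref{eq:final} then shows that $m_\infty$ is continuous. This proves (ii).

\paragraph{Step 4. The exact rate.}
By \eqref{eq:deep} and \eqref{eq:final}, the rate is self-similar unless $\lambda(t_j)/(T-t_j)\to0$ along a sequence $t_j\uparrow T$. In that case \eqref{eq:upper} gives, for large $j$,
\[
 \lambda(t_j)\int_{t_j}^{t_j+\omega\lambda(t_j)}\|v\|^2\,dt\le\frac{C\lambda(t_j)}{T-t_j}\to0 .
\]
Proposition~\ref{prop:static} produces the static state. For a radial solution its components are radial, and Proposition~\ref{prop:radial} in the appendix gives $m_\infty\le m_*$. This proves (iii). \qed

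\section{Stability without symmetry}\label{sec:nonsym}

We return to $k\ge1$ and $\bar M+\delta<k_*M_Q$, and we assume $M\ge\underline M>M_Q$. A solution is \emph{$(\eps,\Lambda)$-trapped} on an interval if, on that interval,
\begin{equation}\label{eq:trapped}
 \lambda\le\Lambda\le\eps,\qquad M-m\le\eps,\qquad H\Lambda^2\le\eps,\qquad|\bP|\Lambda^2\le\eps .
\end{equation}
We always take $\eps\le\min\{\delta,\eps_1\}$. Then the solution is deep and Corollary~\ref{cor:lower} applies. For an interval $I=[t_1,t_2]$, we write $\langle f\rangle_I$ for the mean of $f$, and we put $c_I=(X(t_2)-X(t_1))/|I|$.

\subsection{The virial estimate with a moving center}

\begin{lemma}\label{lem:moving}
There are $\sigma\in(0,1)$ and $C$ such that the following holds for small $\eps$. Let the solution be $(\eps,\Lambda)$-trapped on $[t_1,t_2]$. Let $R$ be constant, and suppose that $|Y_t|\le\frac54$ and $\Lambda+|X-Y|\le\sigma R$ on $[t_1,t_2]$. Then
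\begin{equation}\label{eq:moving}
 \int_{t_1}^{t_2}\lambda^{-2}\,dt\le CR\bigl(\lambda(t_1)^{-2}+\lambda(t_2)^{-2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{eq:virial} with $\eta=\frac{19}{20}$. By \eqref{eq:weights}, and because $\frac{25}{16}\cdot\frac{27}{16}<4\cdot\frac{19}{20}\cdot\frac7{10}$,
\[
 |BY_t|\,|n|\,|v|\le\tfrac{19}{20}\cdot\tfrac w2n^2+\tfrac7{10}|v|^2 .
\]
Write $\psi=\pair\psi\phi\phi+\psi^\perp$, so that $\|\psi^\perp\|^2\le\eps$. By \eqref{eq:GN}, \eqref{eq:deep} and \eqref{eq:moment},
\[
 \int h|\psi|^4\le\frac{C\|\phi\|_\infty^2}{R^2}\int|x-Y|^2\phi^2+C\int|\psi^\perp|^4\le C(\sigma^2+\eps)\lambda^{-2}.
\]
The quantities $H$, $|\bP|$, $R^{-2}$ and $\int|\psi||\nabla\psi|\le C\lambda^{-1}$ have the same upper bound. Therefore
\[
 W_t\ge\tfrac1{20}\|v\|^2-C(\sigma^2+\eps)\lambda^{-2},\qquad|W|\le CR\lambda^{-2}.
\]
Integrate, apply \eqref{eq:lower}, and take $\sigma$ and $\eps$ small. The last term in \eqref{eq:lower} is admissible because $\lambda(t_2)\le R$.
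\end{proof}

\subsection{Exclusion of supersonic motion}

\begin{lemma}[Cherenkov radiation]\label{lem:cherenkov}
For each $A\ge1$ there are $L_0\ge1$ and $\eps>0$ with the following property. If the solution is $(\eps,\Lambda)$-trapped on an interval $J$ such that
\[
 L_0\Lambda\le|J|\le2L_0\Lambda,\qquad\langle\lambda^{-2}\rangle_J\le A\Lambda^{-2},
\]
then $|c_J|\le\frac54$.
\end{lemma}

\begin{proof}
Rescale with $\ell=\Lambda$, keeping the names of the fields. We use only the two wave equations, which are unchanged, and the bounds
\begin{equation}\label{eq:source}
 \|n\|^2+\|v\|^2\le C\lambda^{-2},\quad|X_t|\le C_0,\quad
 \int|x-X|^2\phi^2\le C,\quad\bigl\||\psi|^2-M\phi^2\bigr\|_{L^1}\le C\sqrt\eps .
\end{equation}
Suppose that $|c_J|>\frac54$. We shall choose a small $\eta\le\frac1{20}$ independent of $A$, then a large $A'$ depending on $A$ and $\eta$, and finally $\eps$. Put
\[
 \ell_0=1,\qquad\ell_{i+1}=A'\ell_i^3,\qquad i_*=\lceil C_0^2\eta^{-4}\rceil,\qquad L_0=\ell_{i_*}.
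\]

\paragraph{Step 1. An interval of almost uniform motion.}
For intervals $I\subset J$ define
\[
 \Gamma(I)=|c_I|^2-\frac1{8A}\langle\lambda^{-2}\rangle_I,\qquad S(\ell)=\max_{|I|\ge\ell}\Gamma(I).
\]
For $1\le\ell\le L_0$, the function $S$ is nonincreasing and $\frac{23}{16}\le S\le C_0^2$. So $S(\ell_i)-S(\ell_{i+1})\le\eta^4$ for some $i<i_*$. Choose $I$ with $|I|\ge\ell_{i+1}$ and $\Gamma(I)=S(\ell_{i+1})$. Put $\ell=\ell_i$ and $c=c_I$. Then
\[
 \tfrac98\le|c|\le C_0,\qquad\langle\lambda^{-2}\rangle_I\le8AC_0^2,\qquad|I|\ge A'\ell^3 .
\]

Divide $I$ into equal cells $I'$ of length between $\ell$ and $2\ell$. The average of $\Gamma(I')$ over the cells equals $\Gamma(I)$ plus the average of $|c_{I'}-c|^2$. It is at most $S(\ell)$, so the average of $|c_{I'}-c|^2$ is at most $\eta^4$. Let $f=|c_{I'}-c|$ on each cell and $f=0$ outside $I$. Then $\int f\le\eta^2|I|$.

Call $s\in I$ \emph{good} if the uncentered Hardy--Littlewood maximal function of $f$ is at most $\eta$ at $s$. The other times have measure at most $2\eta|I|$. Put $r=\ell/\eta$. Comparing $X$ with its piecewise linear interpolant gives, for good $s$ and all $t\in I$,
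\begin{equation}\label{eq:good}
 |X(t)-X(s)-c(t-s)|\le\eta|t-s|+C\eta r .
\end{equation}
For small $\eta$ and good $s$, it follows that
\begin{equation}\label{eq:spacelike}
 |t-s|\ge64r\ \text{ and }\ |x-X(s)|\le|t-s|+r\quad\Longrightarrow\quad|x-X(t)|\ge\tfrac1{16}|t-s| .
\end{equation}

Choose times $t_-$ and $t_+$ in the first and last fifth of $I$ at which $\lambda^{-2}\le CA$. Let $\mathcal S$ be a maximal $64r$-separated set of good times in the middle fifth. Then $\#\mathcal S\ge|I|/(1280r)$. We take $A'$ so large that $|I|\ge320r$.

\paragraph{Step 2. Test waves.}
Fix a nonzero real radial $g\in C_c^\infty(B(0,1))$ with $\hat g\ge0$. Let $(\alpha,\beta)$ solve
\[
 \alpha_t=-\diver\beta,\qquad\beta_t=-\nabla\alpha,\qquad(\alpha,\beta)(0)=(0,-\nabla g).
\]
It is supported in $|x|\le|t|+1$. The function $\Theta=\diver\beta$ has Fourier transform $|\xi|^2\hat g(\xi)\cos(t|\xi|)$, so $\Theta$ and $\nabla\Theta$ are bounded. Since $|c|>1$,
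\begin{equation}\label{eq:resonance}
 \int_\R\Theta(t,ct)\,dt=\frac1{2\pi}\int|\xi|^2\hat g(\xi)\,\delta_0(|\xi|-c\cdot\xi)\,d\xi
 =\frac1{\pi\sqrt{|c|^2-1}}\int_0^\infty\varrho^2\hat g(\varrho)\,d\varrho\ge c_1,
\end{equation}
where $c_1>0$ depends only on $g$ and $C_0$. The integrand on the left vanishes for $|t|\ge8$. For $s\in\mathcal S$ put
\[
 (\alpha^s,\beta^s)(t,x)=(\alpha,\beta)\Bigl(\frac{t-s}r,\frac{x-X(s)}r\Bigr).
\]
These are free waves with $L^2$ norm $Cr$. They are mutually orthogonal. Indeed, their inner products are conserved, and by \eqref{eq:spacelike} the waves indexed by $s\ne s'$ have disjoint supports at time $s'$.

\paragraph{Step 3. Work of the source.}
For $s\in\mathcal S$ consider
\[
 \mathcal I_s=\int_{t_-}^{t_+}\!\!\int\phi^2\diver\beta^s\,dx\,dt .
\]
For $|t-s|\le64r$, replace $x$ by $X(s)+c(t-s)$ in the argument of $\diver\beta^s$. This produces the integral \eqref{eq:resonance}. By \eqref{eq:source}, \eqref{eq:good} and $1\le\eta r$, the error is at most $C\eta$. For $|t-s|\ge64r$, use \eqref{eq:spacelike} and Chebyshev's inequality. These times contribute at most
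\[
 \frac Cr\int_{|t-s|\ge64r}\frac{dt}{|t-s|^2}\le C\eta .
\]
We fix $\eta$ so that $\mathcal I_s\ge c_1/2$.

The wave equations give
\[
 \frac d{dt}\int(n\alpha^s+v\cdot\beta^s)=\int|\psi|^2\diver\beta^s .
\]
Integrate over $[t_-,t_+]$ and sum over $s\in\mathcal S$. By \eqref{eq:source} and orthogonality,
\[
 \bigl(\tfrac12Mc_1-C\sqrt\eps\,L_0\bigr)\,\#\mathcal S\le C\sqrt A\,r\,\sqrt{\#\mathcal S}.
\]
If $\sqrt\eps\,L_0$ is small, then $\#\mathcal S\le CAr^2$. Hence $|I|\le CA\eta^{-3}\ell^3$, where $C$ does not depend on $A'$. This contradicts $|I|\ge A'\ell^3$ when $A'$ is large.
\end{proof}

\subsection{Bounded passage time and no return}

\begin{proposition}\label{prop:passage}
For each $0<\nu\le\frac12$ there are $\eps_0>0$ and $L$ with the following property. If the solution is $(\eps_0,\Lambda)$-trapped on $[t_1,t_2]$ and $\lambda(t_1),\lambda(t_2)\ge\nu\Lambda$, then
\[
 t_2-t_1\le L\Lambda\qquad\text{and}\qquad\lambda\ge\Lambda/L\ \text{ on }[t_1,t_2].
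\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:moving} with the constant center $Y=X(t_1)$ and with $\sigma R=\Lambda+C_0(t_2-t_1)$. For some $A=A(\nu)\ge1$ this gives
\begin{equation}\label{eq:fixed}
 \int_{t_1}^{t_2}\lambda^{-2}\,dt\le\tfrac12A\Lambda^{-2}(\Lambda+t_2-t_1).
\end{equation}

\paragraph{The time bound.}
Let $K$ be a large integer. Take $L_0$ and $\eps_0$ from Lemma~\ref{lem:cherenkov}, applied with the constant $AK$. Suppose that $t_2-t_1\ge KL_0\Lambda$. By \eqref{eq:fixed}, there is an interval $J\subset[t_1,t_2]$ with
\[
 KL_0\Lambda\le|J|\le2KL_0\Lambda,\qquad\langle\lambda^{-2}\rangle_J\le A\Lambda^{-2}.
\]
Divide $J$ into $K$ equal pieces. Lemma~\ref{lem:cherenkov} applies to each piece. So the piecewise linear interpolant $Y$ of $X$ at the division points satisfies
\[
 |Y_t|\le\tfrac54,\qquad\Lambda+|X-Y|\le C|J|/K .
\]
Choose times in the first and last third of $J$ at which $\lambda^{-2}\le3A\Lambda^{-2}$. Apply Lemma~\ref{lem:moving} between them, with $R=C|J|/(\sigma K)$. Since $\lambda\le\Lambda$, we obtain
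\[
 \frac{|J|}{3\Lambda^2}\le\frac{CA|J|}{K\Lambda^2}.
\]
This is false for $K>3CA$. Hence $t_2-t_1<KL_0\Lambda$.

\paragraph{The lower bound.}
Now \eqref{eq:fixed} gives $\int_{t_1}^{t_2}\lambda^{-2}\,dt\le C_\nu/\Lambda$. Let $\lambda_{\min}$ be the minimum of $\lambda$ on $[t_1,t_2]$, and suppose $\lambda_{\min}<\nu\Lambda/2$. By \eqref{eq:lip}, $\lambda\le2\lambda_{\min}$ on a subinterval of length $\lambda_{\min}/C_0$. So the integral is at least $1/(4C_0\lambda_{\min})$, and the bound follows.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $M_Q<\underline M<M_0<\bar M<k_*M_Q$. Take $\eps_0$ and $L$ from Proposition~\ref{prop:passage}, and put $\Lambda_j=\nu^{j-1}\lambda_0$ for $j\ge0$. Let $[0,t^*)$ be the maximal subinterval of $[0,T)$ on which
\[
 \lambda<\Lambda_0,\qquad M-m<\eps_0 .
\]
If $\eps$ is small, \eqref{eq:hyp} shows that the solution is $(\eps_0,\Lambda_0)$-trapped there.

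\paragraph{Step 1. Successive scales.}
Put $t_0=0$, and for $j\ge1$ put $t_j=\sup\{t<t^*:\lambda(t)\ge\Lambda_j\}$. Suppose $t_j<t^*$. Then the solution is $(\eps_0,\Lambda_j)$-trapped on $[t_j,t^*)$, and $\lambda(t_j)\ge\nu\Lambda_j$. Apply Proposition~\ref{prop:passage} between $t_j$ and each later time at which $\lambda\ge\Lambda_{j+1}$. This gives
\begin{equation}\label{eq:stages}
 t_{j+1}-t_j\le L\Lambda_j,\qquad\lambda\ge\Lambda_j/L\ \text{ on }[t_j,t_{j+1}).
\end{equation}

\paragraph{Step 2. The bootstrap conditions persist.}
Suppose that $t_j=t^*$ for some $j$. By \eqref{eq:stages}, $t^*\le2L\Lambda_0$ and $\lambda$ is bounded below on $[0,t^*)$. So $t^*<T$. By \eqref{eq:adiabatic},
\[
 M-m(t^*)\le\eps+C(L+1)\Lambda_0<\eps_0
\]
when $\eps$ is small. Therefore $\lambda(t^*)=\Lambda_0=\lambda_0/\nu$.

In case (a) this is impossible, because \eqref{eq:energy} gives $\lambda^2\le M/|H|<\Lambda_0^2$. In case (b), Proposition~\ref{prop:passage} on $[0,t^*]$ gives $\lambda\ge\lambda_0/L$ there. This contradicts (b) if the constant $C$ of the theorem is at least $L$.

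\paragraph{Step 3. Blow-up and its rate.}
Thus $t_j<t^*$ for all $j$. By \eqref{eq:stages}, the times $t_j$ converge to a limit that is at most $2L\Lambda_0$, and $\lambda(t_j)\to0$. This limit must be $T$. For $t\in[t_j,t_{j+1})$, \eqref{eq:stages} gives
\[
 T-t\le2L\Lambda_j\le2L^2\lambda(t).
\]
Conversely, $\lambda(t)\le C_0(T-t)$ by \eqref{eq:lip}. Now \eqref{eq:deep} gives \eqref{eq:rate} on $[0,T)$, and \eqref{eq:adiabatic} gives the assertions on $m_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GM}]
Since $P_a>0$, it is the ground state of $-\Delta+N_a$. So for the solution \eqref{eq:GM} we have $\lambda(t)=a(T-t)$, $\bP=0$, and $m(t)\to M_0:=\|P_a\|^2$. Multiply \eqref{eq:energy} by $\lambda^2$ and let $t\uparrow T$. This gives $\frac12\|V_a\|^2\le M_0-M_Q$. Since $n$ is not constant in time, $V_a\ne0$, and so $M_0>M_Q$.

Restart this solution at any time $t_1$ close to $T$. It satisfies \eqref{eq:hyp} and (b) with $\nu=\frac12$. By continuous dependence, so do all $k$-symmetric solutions with nearby initial data. Theorem~\ref{thm:A} shows that they blow up at the self-similar rate. Their blow-up time is within $C(T-t_1)$ of $t_1$, and their limiting trapped mass is within $C(T-t_1)$ of its value at $t_1$. Letting $t_1\uparrow T$ proves the continuity statement.
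\end{proof}

\appendix
\section{The ground mass of radial static states}

The proof uses the multiplier $r^{4/3}$, which is familiar from generalized Pohozaev identities for the scalar equation \cite{SW}.

\begin{proposition}\label{prop:radial}
There is an absolute constant $m_*$ that bounds the ground mass of every static state with radial components.
\end{proposition}

\begin{proof}
Since $\int_1^\infty\rho\,dr<\infty$, nonzero radial solutions with $\mu_i>0$ behave like Bessel functions at infinity and are not in $L^2$. So $\mu_i\le0$. The $\ell^2$-valued function $u=(\phi_i)$ lies in $H^1$ and satisfies
\[
 u''+u'/r=(\mathsf D-\rho)u,\qquad\mathsf D=\operatorname{diag}(-\mu_i),\qquad\rho=|u|^2 .
\]
By elliptic regularity, $u$ is smooth and $u,u'\to0$ at infinity. Apply the mass-preserving scaling that makes $\max\rho=1$. The lowest eigenvalue becomes $-\varkappa^2$, where $0\le\mathsf D\le\varkappa^2\le1$.

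\paragraph{The depth of the well.}
Put $q=\pair{\mathsf Du}u_{\ell^2}\ge0$ and $E=|u'|^2-q+\frac12\rho^2$. Then $E'=-2|u'|^2/r$, $E(0)\le\frac12$ and $E(\infty)=0$. So $0\le E\le\frac12$, which gives $|u'|^2\le\frac32$ and $|\rho'|\le3$. Thus $\rho\ge\frac12$ on a disc of radius $\frac16$. In the plane every nonzero nonpositive potential has a bound state. Hence $\varkappa\ge\varkappa_0$ for an absolute constant $\varkappa_0>0$.

\paragraph{The size of the well.}
From $\frac12\Delta\rho=|u'|^2+q-\rho^2$ we obtain $(r^{4/3}E)'=-r^{1/3}(\frac13\Delta\rho+\frac23q)$. Integration gives
\[
 r^{4/3}E(r)+\frac23\int_0^rs^{1/3}q\,ds=-\frac13r^{1/3}\rho'(r)-\frac29\int_0^rs^{-2/3}\rho'\,ds .
\]
The last integral is bounded: use $|\rho'|\le3$ on $[0,1]$ and integrate by parts on $[1,r]$. Each interval $[R,2R]$ contains a point where $|\rho'|\le1/R$. Since $E$ is nonincreasing, we conclude that
\[
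 E(r)\le Cr^{-4/3}\quad(r\ge2),\qquad\int_0^\infty s^{1/3}q\,ds\le C .
\]
Suppose that $\rho(r_1)\ge\varkappa^2/2$ with $r_1$ large. On $[r_1,r_1+\varkappa_0^2/12]$ we then have $\rho\ge\varkappa_0^2/4$ and $q\ge\frac12\rho^2-E\ge\varkappa_0^4/64$. This forces $r_1^{1/3}\le C$. So $\rho\le\varkappa^2/2$ outside a ball of absolute radius $R_*$.

\paragraph{The ground mass.}
The ground component $\phi_1$ satisfies $|\phi_1|^2\le\rho\le1$ and $\int(\varkappa^2-\rho)|\phi_1|^2\le0$. Therefore
\[
 \frac{\varkappa^2}2\int_{r>R_*}|\phi_1|^2\le\int_{r<R_*}\rho|\phi_1|^2\le\pi R_*^2 ,
\]
and $\|\phi_1\|^2\le\pi R_*^2(1+2\varkappa_0^{-2})$.
\end{proof}

\end{document}
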